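\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{question}{Question}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\db}{\overline{\partial}}

\begin{document}

\title{Pseudoholomorphic laminations in symplectic four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Background}

Let $(X,\omega)$ be a closed connected symplectic $4$-manifold with canonical class $K$, and let $J$ be a compatible almost-complex structure. We identify $H_2(X)$ with $H^2(X)$. A closed $J$-holomorphic curve minimises area in its homology class, which is integral. For a real class the natural substitute for an embedded curve is a measured family of disjoint curves, which need not close up. We call a closed positive current $T$ {\it laminar} if for each $\epsilon>0$ there are disjoint balls $B_i\subset X$ and currents $T_i\leq T$ on $B_i$, together carrying all but $\epsilon$ of the mass of $T$, such that each $T_i$ is an integral of pairwise disjoint, properly embedded $J$-holomorphic discs.

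The problem is to decide whether such objects exist when $J$ is not integrable, and in which classes. We recall the earlier work.
\begin{itemize}
\item In codimension one, minimising laminations in real homology classes are the subject of the theory of Moser and Bangert \cite{Ba1}. That theory depends on ordering hypersurfaces, which is not possible in higher codimension.
\item On tori, Moser \cite{Mo} proved a KAM theorem for foliations by pseudoholomorphic curves, for $J$ close to a constant structure. Away from this regime Bangert \cite{Ba2} found one entire curve, for every $J$ tamed by the standard form. His method has been extended to other manifolds with infinite fundamental group by Cattalani \cite{Ca} and Nguyen \cite{Ng}.
\item When $J$ is integrable, laminar currents arise in complex dynamics. They are obtained as limits of curves whose genus is at most a fixed multiple of their area; see Dujardin \cite{Du} and de Th\'elin \cite{dT}.
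\item When $b^+=1$, curves of this kind can be found from Taubes' theorem \cite{Ta} and wall-crossing, as in Li and Liu \cite{LL}. When $b^+>1$ only finitely many classes have non-zero Gromov invariant, and for a K3 surface only the zero class does. The surfaces of Donaldson \cite{Do1} exist for any $b^+$, but their genus is quadratic in their area.
\end{itemize}

In this article we solve the problem for generic $J$ on minimal manifolds with $b^+>1$. By a {\it cycle} we mean a finite sum $C=\sum w_iC_i$ of distinct irreducible closed $J$-curves with real weights $w_i>0$. We put
$$\gamma(C)=\sum w_i(g_i-1),$$
where $g_i$ is the geometric genus of $C_i$. The {\it curve cone} is the closure in $H^2(X;\R)$ of the set of classes of cycles.

\begin{thm}
Suppose that $(X,\omega)$ is minimal and $b^+(X)>1$. For each $J$ in a residual set of compatible almost-complex structures there is a constant $\Gamma$ with the following property. Let $H\subset H^2(X;\R)$ be any maximal positive subspace and let $e$ be any non-zero element of $H^\perp$. Then
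\begin{itemize}
\item the affine space $e+H$ contains exactly one class $n$ in the curve cone with $n^2=0$;
\item $n$ is a limit of classes of cycles $C$ with $\gamma(C)\leq\Gamma\,\omega\cdot C$;
\item $n$ is represented by a closed positive laminar current.
\end{itemize}
For fixed $H$, the $H$-component of $n$ is a $1$-Lipschitz function of $e$. Thus the null rays of the curve cone form a sphere of dimension $b^--1$.
\end{thm}

These currents are calibrated by $\omega$, so they minimise mass in their real homology classes. We do not treat non-generic $J$, and we do not determine the conformal type of the leaves. In particular we do not settle whether every tamed K3 surface contains an entire curve; see Section 6.

The plan of the proof is as follows. In Section 2 we find $J$-curves whose classes span a maximal positive subspace. The complement of their union has $b^+=0$, so its relative Seiberg--Witten invariants are non-zero in infinitely many classes, whatever the invariants of $X$ may be. In Section 3 we use this to produce curves with a sharp bound on area and a linear bound on genus, whose class is prescribed only modulo the positive subspace. Section 4 is a convexity argument which produces the null classes, and Section 5 passes to laminar currents.

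\section{Holomorphic divisors}

Write $\Lambda\subset\Lambda^+$ for the rank two bundle of $J$-anti-invariant $2$-forms, the real parts of $(2,0)$-forms. A tangent plane is complex if and only if $\Lambda$ vanishes on it.

\begin{lem}
For $J$ in a residual set the following hold.
\begin{enumerate}
\item No non-zero section of $\Lambda$ is closed, and the classes of $J$-compatible symplectic forms make up an open convex cone.
\item Every irreducible closed $J$-curve has genus at least $1$ and $C^2\geq2\delta(C)$, where $\delta$ is its number of double points, suitably counted.
\item Any finite set of distinct irreducible $J$-curves can be deformed, through $J$-curves of the same genera, to immersed curves whose union has only transverse double points.
\end{enumerate}
\end{lem}

The operator $d$ on sections of $\Lambda$ has injective symbol, so the dimension of its kernel is finite and upper semicontinuous in $J$. To see that it vanishes on an open dense set, suppose instead that it is constant and positive on some open set. Then a closed section $\beta\neq0$ extends smoothly along any path $J_t$. The derivative $\dot\beta$ is closed and $\dot\beta\wedge\omega=0$. A variation of $J$ is an arbitrary homomorphism $\Lambda\to\Lambda^-$, so we can arrange that $\dot\beta^-=d^-a$ for any $1$-form $a$ supported in a ball where $\beta\neq0$. Then $\dot\beta-da$ is closed and self-dual. Hence all the forms $da\wedge\omega$ lie in a finite-dimensional space, which is absurd.

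When the kernel vanishes, the harmonic projections of the forms $f\omega$, for functions $f$, fill the space of self-dual harmonic forms. If $h$ is the projection of $f\omega$ then $f\omega-h=d^+a$ for some $a$, and $h+da$ is closed and $J$-invariant. Anti-self-dual forms are also $J$-invariant. So every class has a closed $J$-invariant representative, which gives the first item.

By Taubes \cite{Ta}, $K$ is represented by a cycle, possibly empty. If $K\cdot C<0$ then $C$ is a component of it with $C^2<0$, and the adjunction formula makes $C$ an exceptional sphere. So minimality gives $K\cdot C\geq0$. For generic $J$ the index $2g-2-2K\cdot C$ is non-negative. Thus $g\geq1$, and $C^2-2\delta=2g-2-K\cdot C\geq0$. The third item is standard transversality: for generic $J$, critical points, tangencies and triple points occur in positive codimension in the moduli spaces \cite[Chapter 2]{We}.

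\medskip

We fix such a $J$ from now on. Note that any two classes in the curve cone have non-negative product.

\begin{prop}
Let $\Omega$ be a $J$-compatible symplectic form with $[\Omega/2\pi]$ integral. For large $k$ the class $k[\Omega/2\pi]$ contains a connected embedded $J$-curve $S$ such that $H_1(S;\Z)\to H_1(X;\Z)$ is onto.
\end{prop}

Let $L$ be a line bundle with curvature $-i\Omega$. Multiply the metric defined by $\Omega$ and $J$ by $k$, and put $\epsilon=k^{-1/2}$. In this proof norms refer to the rescaled metric and constants are independent of $k$. By \cite{Do1} (see \cite{Au} for the higher derivatives) there are sections $s$ of $L^k$ with
$$|\nabla^js|\leq C_j,\qquad|\nabla^j\db s|\leq C_j\epsilon,\qquad|\partial s|\geq\eta\ \hbox{ where }\ |s|\leq\eta.$$
The zero set $\Sigma$ is connected and carries $H_1(X)$. It has bounded geometry and a tubular neighbourhood of fixed radius, and its tangent planes are within $O(\epsilon)$ of being complex. We will deform it to a $J$-curve.

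For a section $\beta$ of $\Lambda|_\Sigma$, let $\hat\beta$ be its extension to the tube by parallel transport in $\Lambda$ along normal geodesics. For a small normal field $\sigma$ define a section $\Phi(\sigma)$ of $\Lambda|_\Sigma$ by
$$\langle\Phi(\sigma),\beta\rangle=\int_\Sigma(\exp\sigma)^*\hat\beta,$$
where the bracket is the $L^2$ pairing. Then $\Phi(\sigma)$ is a smooth function of $\sigma$ and $\nabla\sigma$, with uniform bounds, and we want to solve $\Phi(\sigma)=0$. Write $\Phi(\sigma)=\Phi(0)+P\sigma+Q(\sigma)$, where $P$ is the linearisation. By Stokes' theorem
\begin{equation}\label{stokes}
\langle\Phi(\sigma)-\Phi(0),\beta\rangle=\int_{[0,1]\times\Sigma}(\exp t\sigma)^*d\hat\beta,\qquad
\langle P\sigma,\beta\rangle=\int_\Sigma i_\sigma d\hat\beta .
\end{equation}
So, up to an error $O(\epsilon)$ in its coefficients and a bundle isomorphism, $P^*$ is the $\db$-operator on the restriction of the canonical bundle to $\Sigma$. Take the conjugate exponents $p=8$, $q=8/7$, and put
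$$\|\beta\|_*=\|\nabla\beta\|_{L^q}+\epsilon\|\beta\|_{L^q},\qquad
m=\|P^*\beta\|_{L^q}+\epsilon\|\beta\|_{L^q}.$$

\begin{lem}
For each $\beta$ there is a section $\tilde\beta$ of $\Lambda$ over $X$ such that, for all $j$,
$$\|\beta-\tilde\beta\|_{L^q_1(\Sigma)}+\|\nabla\tilde\beta\|_{L^q_j(X)}+\epsilon\|\tilde\beta\|_{L^q(X)}\leq C_jm.$$
\end{lem}

Write $\beta={\rm Re}\,\theta$, with $\theta$ a section of the canonical bundle $K_X$. Let $M=\|P^*\beta\|_{L^q}+\|\beta\|_{L^q}$, so that $\epsilon M\leq m$. For objects on $X$, the symbols $O(m)$ and $O(M)$ denote bounds in every $L^q_j$. For families of local objects we take the $\ell^q$ sum over a cover of bounded multiplicity.

Cover $\Sigma$ by charts $(z,w)$ of fixed size in which $J$ is standard up to $O(\epsilon)$ and $s$ is $w$ times an approximately holomorphic frame. Let $\kappa$ be a local frame of $K_X$ with $\nabla\kappa=O(\epsilon)$, and write $\theta=f\kappa$. Elliptic regularity for $P^*$ bounds $f$ by $CM$ in $L^q_1$, and hence $\partial f/\partial\bar z$ by $Cm$ in $L^q$. So $f$ is within $Cm$ in $L^q_1$ of a holomorphic function $f_i(z)$. On the $i$th chart put $\theta_i=f_i(z)\kappa$. Then $\theta_i=O(M)$ and $\db\theta_i=O(m)$.

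On an overlap, $\theta_i-\theta_j$ is within $O(m)$ of a function holomorphic in $(z,w)$, times $\kappa$, and that function is $O(m)$ on $w=0$. Dividing by $w$ gives $\theta_i-\theta_j=s\,O(M)+O(m)$. Let $\theta'=\sum\chi_i\theta_i$, with cut-off functions satisfying $\sum\chi_i=1$ on a fixed tube around $\Sigma$. Since $|s|$ is bounded below outside any fixed tube, we obtain
$$\db\theta'=s\alpha+O(m),\qquad\alpha\in\Omega^{0,1}(K_X\otimes L^{-k}),\quad\alpha=O(M).$$
The operator $\db^2$ has coefficients $O(\epsilon)$, so $s\,\db\alpha=O(m)$. By Taylor's formula the derivatives of a smooth function $F$ are bounded by finitely many more derivatives of $wF$. Therefore $\db\alpha=O(m)$.

Now let $\Box=\db\,\db^*+\db^*\db$ act on $\Omega^{0,1}(K_X\otimes L^{-k})$. These forms are negative spinors and the curvature of $L$ is self-dual, so the Lichnerowicz formula gives $2\Box=\nabla^*\nabla+O(\epsilon)$. Also $\|\phi\|_{L^2}\leq C\|\nabla\phi\|_{L^2}$, as one sees by integrating $k\Omega\wedge\langle\nabla\phi\wedge\nabla\phi\rangle$ by parts. So $\Box$ is uniformly coercive, and it remains so after conjugation by a slowly growing exponential weight. The kernel of $\Box^{-1}$ therefore decays exponentially at the unit scale. Since balls have polynomial volume growth, $\Box^{-1}$ preserves the bounds $O(m)$ and $O(M)$.

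Put $v=\db^*\Box^{-1}\alpha$ and $r=\alpha-\db v=\db^*\db\,\Box^{-1}\alpha$. Then $\db r$ and $\db^*r$ are $O(m)$, and so $r=O(m)$. The section $\tilde\theta=\theta'-sv$ agrees with $\theta'$ on $\Sigma$, and it satisfies $\tilde\theta=O(M)$ and $\db\tilde\theta=O(m)$. The elliptic estimates for $\db$ on $K_X$, taken in the original metric and then rescaled, give
$$\|\nabla\tilde\theta\|_{L^q_j}\leq C_j\big(\|\db\tilde\theta\|_{L^q_j}+\epsilon\|\tilde\theta\|_{L^q}\big).$$
So we can take $\tilde\beta={\rm Re}\,\tilde\theta$.

\begin{lem}
For large $k$ and all $\beta$,
$$\|\beta\|_*\leq C\|P^*\beta\|_{L^q},\qquad|\langle\Phi(0),\beta\rangle|\leq C\epsilon^{1/2}\|\beta\|_*.$$
\end{lem}

We use the equation of currents
\begin{equation}\label{PL}
2\pi\Sigma=k\Omega+d\,{\rm Im}(\nabla s/s).
\end{equation}
The function $|s|^{-1}$ has bounded integral over unit balls. So (\ref{PL}) implies that $\Sigma/k$ converges to $\Omega/2\pi$.

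Suppose the first inequality fails along a sequence $k\to\infty$, so that $\|\beta\|_*=1$ and $\|P^*\beta\|_{L^q}\to0$. By Lemma 2 and the trace inequality, $\epsilon\|\beta\|_{L^q}$ and $\epsilon\|\tilde\beta\|_{L^q}$ are bounded above and below. Suitable constant multiples of the $\tilde\beta$ then have unit $L^q$ norm and bounded $L^q_1$ norm in the original metric. A subsequence converges in $L^q$ to a section $b\neq0$ of $\Lambda$.

Let $V$ be a fixed vector field on $X$. The $J$-invariant part of the Lie derivative $L_V\hat\beta$ is an algebraic expression $R_V(\hat\beta)$. By (\ref{stokes}),
$$\langle V^\perp,P^*\beta\rangle=\int_\Sigma L_V\hat\beta=\int_\Sigma R_V(\beta)+\int_\Sigma\big(L_V\hat\beta-R_V(\hat\beta)\big).$$
Compare these terms with $\|V\|_{L^p(\Sigma)}\|\beta\|_*$. The left side is of smaller order by hypothesis. The last term is also of smaller order, because an anti-invariant form restricts to $\Sigma$ with a factor $O(\epsilon)$. For smooth $b'$, Lemma 2 and the trace inequality bound the mean $L^q$ distance between the normalised $\beta$ and $b'$ over $\Sigma$ by a multiple of the distance from $b$ to $b'$, plus $o(1)$. So we can pass to the limit in the remaining term, and we get
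$$0=\int_X\Omega\wedge R_V(b)=\int_X\Omega\wedge L_Vb=-\int_Xd(i_V\Omega)\wedge b.$$
As $V$ is arbitrary, $b$ is closed, and hence smooth. This contradicts Lemma 1.

For the second inequality, note that $\langle\Phi(0),\beta\rangle=\int_\Sigma\beta$. The volumes of $X$ and $\Sigma$ are $O(\epsilon^{-4})$, so the constant function $1$ has $L^p$ norm $O(\epsilon^{-1/2})$. Replacing $\beta$ by $\tilde\beta$ thus changes the integral by $O(\epsilon^{1/2}m)$. We apply (\ref{PL}) to $\tilde\beta$, using $\Omega\wedge\tilde\beta=0$. Up to sign, ${\rm Im}(\nabla s/s)$ equals $(d\log|s|)\circ J+O(\epsilon/|s|)$. For any function $u$, the anti-invariant part of $d(du\circ J)$ is a contraction of $du$ with the Nijenhuis tensor. This tensor is $O(\epsilon)$ and its derivative is $O(\epsilon^2)$. Integrating by parts,
$$\Big|\int_\Sigma\tilde\beta\Big|\leq C\epsilon\int_X(1+|s|^{-1})\big(|\nabla\tilde\beta|+\epsilon|\tilde\beta|\big).$$
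By Lemma 2, the Sobolev embedding on unit balls and H\"older's inequality, this is $O(\epsilon^{1/2}m)$. Since $m\leq C\|\beta\|_*$, the lemma follows.

\medskip

To finish the proof of Proposition 1, give sections $E$ of $\Lambda|_\Sigma$ the norm
$$\|E\|=\|E\|_{L^p_1}+\sup_\beta|\langle E,\beta\rangle|/\|\beta\|_*.$$
By Lemma 3, the Hahn--Banach theorem and local elliptic estimates, the equation $P\sigma=E$ has a solution with $\|\sigma\|_{L^p_2}\leq C\|E\|$. Also $\|\Phi(0)\|\leq C\epsilon^{1/2}$. The form $d\hat\beta$ is linear in $(\nabla\beta,\epsilon\beta)$ with uniformly smooth coefficients. So (\ref{stokes}) and the uniform embedding $L^p_2\subset C^1$ give, for small $\sigma$ and $\sigma'$,
$$\|Q(\sigma)-Q(\sigma')\|\leq C\big(\|\sigma\|_{L^p_2}+\|\sigma'\|_{L^p_2}\big)\|\sigma-\sigma'\|_{L^p_2}.$$
Successive approximation now produces a solution of $\Phi(\sigma)=0$ with $\|\sigma\|_{C^1}=O(\epsilon^{1/2})$. Its graph is the curve $S$.

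\section{Curves in the complement of a divisor}

Let $D=D_1\cup\dots\cup D_{b^+}$ be a union of curves supplied by Proposition 1, meeting in transverse double points, whose classes are a basis for a positive subspace $H$. It is connected, since the product of two compatible classes is positive. Let $\Omega$ be a $J$-compatible symplectic form with
$$[\Omega]=\sum a_j[D_j],\qquad a_j>0.$$
For a class $x$ in $H$ or $H^\perp$ we write $|x|=|x^2|^{1/2}$.

\begin{prop}
Let $e_k\in H^\perp$ be integral classes with $|e_k|\to\infty$. Then there are cycles $C_k$ with
$$[C_k]\in e_k+H,\qquad\Omega\cdot C_k\leq(1+o(1))\,|\Omega|\,|e_k|,\qquad\gamma(C_k)\leq c\,|e_k|$$
for large $k$. The constant $c$ depends only on $D$ and on positive upper and lower bounds for the $a_j$.
\end{prop}

We use embedded contact homology with coefficients in $\Z/2$. Let $(W,d\lambda)$ be a Liouville domain with connected boundary $Y$, and suppose the contact structure has torsion first Chern class. Write $ECH(Y)$ for the part generated by null-homologous orbit sets, graded so that the empty set has degree $0$. A non-zero class $\sigma$ has a spectral invariant $c_\sigma$, the least action needed to represent it. This is monotone and homogeneous under rescalings of the contact form. We need three facts.
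\begin{itemize}
\item If $\sigma_k$ are non-zero homogeneous classes with degrees $I_k\to\infty$, then $c_{\sigma_k}^2/I_k\to\int_Y\lambda\wedge d\lambda$. This is \cite[Theorem 1.3]{CHR}.
\item Each $e\in H_2(W;\Z)$ defines a map $\Psi_e:ECH(Y)\to\Z/2$. Under Taubes' isomorphism of $ECH_*$ with $\widehat{HM}^{-*}$, it is the pairing with the relative Seiberg--Witten invariant of $W$, for the canonical spin$^c$ structure twisted by $e$. Suppose the contact form is nondegenerate and $\Psi_e(\sigma)\neq0$. Then, for an admissible almost-complex structure on the completion of $W$, some orbit set in any given cycle representing $\sigma$ bounds a broken holomorphic current of ECH index $0$, whose class in $H_2(W,Y)$ is that of $e$. See \cite[Theorem 1.9]{HT}, with \cite[Section 3]{CHR} for the decomposition by classes and \cite{CG} for the index.
\item For generic structures, levels in the symplectisation have ECH index $I\geq0$ and simple curves have Fredholm index ${\rm ind}\geq0$. If the simple curves $u_i$ in the completion of $W$ all have genus at least $1$, then
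\begin{equation}\label{union}
I\Big(\sum d_iu_i\Big)\geq\sum d_i\,{\rm ind}(u_i).
\end{equation}
This follows from \cite[Theorems 4.15 and 5.1]{Hu}. The self-intersection term there is $\frac12(2g-2+{\rm ind}+h+4\delta)$, with $h,\delta\geq0$, so it is non-negative when $g\geq1$.
\end{itemize}

We first construct $W$. By an isotopy supported in small balls around the double points, replace $D$ by a symplectic configuration $D'$ whose branches are $\Omega$-orthogonal \cite[Lemma 2.3]{Go}. Near each $D_j'$ there is a circle action rotating the normal discs, with generator $V_j$ and Hamiltonian $\mu_j\geq0$. Near a double point the two actions are those of the standard product model \cite{ML}. Choose angular forms $\psi_j$, supported near $D_j'$, with $\psi_j(V_l)=\delta_{jl}$ near $D_l'$. The smooth form $d\psi_j$ represents $-[D_j]$, so on $X\setminus D'$ we have
$$\Omega=d\lambda,\qquad\lambda=\lambda_0-\sum a_j\psi_j,$$
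with $\lambda_0$ smooth on $X$. Near $D_j'$ the Liouville field $Z$ satisfies
\begin{equation}\label{liou}
d\mu_j(Z)=\lambda(V_j)=-a_j+O(\mu_j^{1/2}).
\end{equation}
Fix a smooth function $\chi$ with $\chi(0)>1$, with $\chi'<0$ on $[0,1)$ and with $\chi=0$ on $[1,\infty)$. For small $\rho$ the set
$$W_\rho=\Big\{\sum\chi(\mu_j/\rho)\leq1\Big\}$$
is a Liouville domain, by (\ref{liou}). Its boundary $Y_\rho$ is connected and has contact volume at most $\Omega^2$.

We drop the subscript when only the topology matters, and write $N$ for the closure of $X\setminus W$. The intersection form of $N$ is nondegenerate. So, with real coefficients, $H^2(N)\to H^2(Y)$ is zero and $H^1(N)\to H^1(Y)$ is onto. In particular the Chern class of the contact structure is torsion. An integral class $e\in H^\perp$ has zero product with each $D_j$, so it comes from $H_2(W;\Z)$.

\begin{lem}
For every integral $e\in H^\perp$ there is a class $\sigma\in ECH(Y)$, of degree $-e^2+K\cdot e$, with $\Psi_e(\sigma)\neq0$.
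\end{lem}

Remove a ball from $W$ to get a cobordism from $S^3$ to $Y$. It has $b^+=0$, since $H_2(W)$ maps to $H^\perp$. It is enough to show that the image of the relative invariant in $\overline{HM}(Y)$ is non-zero. We recall how this is computed; see \cite[Chapter 35]{KM}, and \cite{LM} for the maps induced by negative semidefinite cobordisms.

Let ${\bf T}_Y$ and ${\bf T}_W$ be the tori $H^1(\,\cdot\,;\R)/H^1(\,\cdot\,;\Z)$. For a torsion spin$^c$ structure, $\overline{HM}(Y)$ is the coupled Morse homology of ${\bf T}_Y$. Filtering by Morse index gives a spectral sequence starting from $H_*({\bf T}_Y)[U,U^{-1}]$, and this collapses if the integral triple cup product of $Y$ vanishes. When $b^+(W)=0$ the reducible solutions on the cobordism are parametrised by ${\bf T}_W$. The leading term of the image of a generator of $\overline{HM}(S^3)$ is then a power of $U$ times the image of $[{\bf T}_W]$ in $H_*({\bf T}_Y)$.

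In our case the triple cup product vanishes by Stokes' theorem, because every class in $H^1(Y;\R)$ extends over $N$. Also $H_1(W,Y)=H_1(X,D)=0$, by Proposition 1. So $H^1(W;\Z)$ is a direct summand of $H^1(Y;\Z)$, and ${\bf T}_W$ embeds as a subtorus of ${\bf T}_Y$. Its class is non-zero modulo $2$, so $\Psi_e\neq0$.

Finally, a relative class in $W$ which bounds an orbit set of degree $I$, and is equal to $e$ in $H_2(W,Y)$, is the sum of $e$ and a chain in $Y$. Its ECH index is $I+e^2-K\cdot e$. So $\Psi_e$ can be non-zero only in the degree stated.

\medskip

We can now prove Proposition 2. Fix a small $\rho_0$ and apply Lemma 4 to $e_k$. The resulting classes have spectral invariants at most $(1+o(1))|\Omega||e_k|$ on $Y_{\rho_0}$. By (\ref{liou}), the Liouville flow carries $Y_{\rho_0}$ to any $Y_\rho$ with $\rho<\rho_0$ in time $O(\rho_0)$. So, on all these hypersurfaces, the invariants are less than
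$$E_k=(1+C\rho_0+o(1))\,|\Omega|\,|e_k|,$$
where $E_k$ does not depend on $\rho$. As $\rho_0$ is arbitrary, it suffices to construct a cycle of area at most $E_k$. From here on $k$ is fixed.

Shrinking the balls used to define $D'$ changes it by an isotopy through orthogonal configurations, and hence by a symplectomorphism of $X$. Applying these symplectomorphisms to the $W_\rho$, and letting $\rho\to0$, we get Liouville domains $W^\nu$ which eventually contain any compact subset of $X\setminus D$. Perturb their boundaries very slightly to be nondegenerate. Choose generic admissible structures $J^\nu$ on their completions, converging smoothly to $J$ on compact subsets of $X\setminus D$.

For each $\nu$ we get a broken current of ECH index $0$. Let $\sum d_iu_i$ be its level in the completion of $W^\nu$. This has ECH index at most $0$. The total action of its ends, and so its area in $W^\nu$, is at most $E_k$. By exactness every $u_i$ has at least one end.

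Before perturbation, each Reeb orbit is an orbit of a combination of at most two of the $V_j$. It bounds a small disc meeting $D_j'$ some number $p_j\geq0$ of times, and its action is close to $\sum a_jp_j$. Capping the ends of $u_i$ with these discs gives a class $A_i\in H_2(X)$ with $A_i\cdot D>0$. The class $A=\sum d_iA_i$ lies in $e_k+H$ and satisfies
$$A\cdot D_j\geq0,\qquad\sum a_jA\cdot D_j\leq2E_k.$$
Hence $A=O(|e_k|)$, and $\sum d_i$ is bounded independently of $\nu$.

Trivialise the contact planes along the orbits invariantly under the circle actions. Before perturbation the linearised flow is a shear, so afterwards each orbit of action at most $E_k$ has Conley--Zehnder index $-1$, $0$ or $1$. These trivialisations are those of the logarithmic tangent bundle, so the relative Chern number of $u_i$ is $-(K+D)\cdot A_i$. If $u_i$ has genus $g_i$, the index formula gives
\begin{equation}\label{index}
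{\rm ind}(u_i)=2g_i-2-2(K+D)\cdot A_i+\sum_{\rm ends}(1+CZ)\ \geq\ 2g_i-2-2(K+D)\cdot A_i.
\end{equation}

We need to know what happens as $\nu\to\infty$ to a sequence of such components with bounded genus. By Fish's compactness theorem \cite{Fi}, a subsequence converges on compact subsets of $X\setminus D$ to a proper nodal $J$-curve, with no increase in area or genus. A closed positive current of finite mass on the complement of a $J$-curve extends by zero to a closed current \cite{El}. An integral closed positive current in an almost-K\"ahler $4$-manifold is a sum of closed $J$-curves \cite{RT}. So each non-constant component of the limit is a finite branched cover of a closed $J$-curve with its points on $D$ removed. If the cover has degree $d$ and genus $g$, and the image has genus $g'$, the Riemann--Hurwitz formula gives
\begin{equation}\label{RH}
d(g'-1)\leq g-1.
\end{equation}

It follows that no $u_i$ has genus $0$ once $\nu$ is large. Indeed $D$ is aspherical and $A_i\cdot D>0$, so a component of genus $0$ must leave a fixed regular neighbourhood of $D$. By monotonicity a sequence of them would have a non-constant limit. Then (\ref{RH}) would give a closed $J$-curve of genus $0$, contrary to Lemma 1.

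So (\ref{union}) applies, and ${\rm ind}(u_i)=0$ for every $i$. By (\ref{index}),
$$\sum d_i(g_i-1)\leq(K+D)\cdot A\leq c\,|e_k|.$$
The genera are thus bounded independently of $\nu$, and we can pass to the limit in every component. We obtain a cycle $C_k$ of area at most $E_k$, and $\gamma(C_k)\leq c|e_k|$ by (\ref{RH}). Every class in $H^\perp$ is represented by a closed form with compact support in $X\setminus D$, so it has the same product with $C_k$ as with $e_k$. Therefore $[C_k]\in e_k+H$, and the proof is complete.

\section{Null classes}

Proposition 2 does not locate the $H$-component of $[C_k]$, so we cannot simply take the limit of these classes. Instead we use it to test a convex cone. For $\Gamma>0$ let ${\cal C}_\Gamma$ be the closure of the set of classes of cycles with $\gamma(C)\leq\Gamma\,\omega\cdot C$. It is a closed convex cone.

\begin{lem}
Let $x_0$ be a class with $x_0^2=0$ and $x_0\cdot\omega>0$. There is a constant $\Gamma$ such that, for every null class $x$ near $x_0$, some non-zero $A\in{\cal C}_\Gamma$ has $A\cdot x\leq0$.
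\end{lem}

The span of $[\omega]$ and $x_0$ has signature $(1,1)$. Choose a maximal positive subspace $\Theta$ of its orthogonal complement. The projection of $x_0$ to $\R[\omega]\oplus\Theta$ is a positive multiple of $[\omega]$. Take a small simplex in $[\omega]+\Theta$ with $[\omega]$ in its interior, and move its $b^+$ vertices slightly to make them rational. By Lemma 1 and Proposition 1, multiples of these vertices are the classes of the components of a divisor $D$ as in Section 3. Let $H$ be their span.

Every null $x$ near $x_0$ can be written as $x=[\Omega]+e$, where $e\in H^\perp$ and $[\Omega]=\sum a_j[D_j]$, with the $a_j$ bounded above and below by positive constants. We can take $\Omega$ compatible with $J$, and $|\Omega|=|e|$ since $x$ is null. As $H^\perp$ is rational, it contains integral classes $e_k$ with $e_k/k\to e$.

Let $C_k$ be the cycles given by Proposition 2. The area of a cycle is comparable to the norm of its class. So a subsequence of $[C_k]/k$ converges to some $A\in e+H$, and $\omega\cdot C_k$ is at least a fixed multiple of $|e_k|$. Thus $A$ is a non-zero element of ${\cal C}_\Gamma$, for a constant $\Gamma$ independent of $x$. Finally
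$$A\cdot x=A\cdot\Omega+e^2\leq|\Omega|\,|e|-|e|^2=0.$$

\medskip

By Proposition 1 there are finitely many curves $S_i$ whose classes generate a cone with $[\omega]$ in its interior. The null rays $x$ with $x\cdot S_i\geq0$ for all $i$ form a compact set, on which $x\cdot\omega>0$. So we can fix one $\Gamma$ such that Lemma 5 holds for all of them, and such that ${\cal C}={\cal C}_\Gamma$ contains every $[S_i]$. This is the constant in Theorem 1.

Let ${\cal C}^*$ be the dual cone with respect to the intersection form. By the choice of $\Gamma$, its interior contains no null class. The interior is connected and contains $[\omega]$, so
$$a^2\geq0\quad\hbox{for all }a\in{\cal C}^*.$$
Now let $H$ be any maximal positive subspace and let $e\in H^\perp$, with $|e|=1$. The convex set
$$B=\{e+h:h\in H,\ |h|<1\}$$
consists of classes of negative square, so it is disjoint from ${\cal C}^*$. A separating hyperplane gives a non-zero class $n\in{\cal C}^{**}={\cal C}$ which is non-positive on $B$. Write $n=n^++n^-$, with $n^+\in H$ and $n^-\in H^\perp$. Then
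$$|n^+|\leq-n^-\cdot e\leq|n^-|.$$
On the other hand $n^2\geq0$, since $n$ lies in the curve cone. So both inequalities are equalities. Thus $n^2=0$ and $n^-$ is a positive multiple of $e$. After scaling we have a null class in ${\cal C}\cap(e+H)$.

For uniqueness we use the argument of Donaldson \cite[Proposition 1]{Do2} for constraints with negative chords, where the class is also prescribed modulo a maximal positive subspace. If $n_1$ and $n_2$ are null classes in the curve cone then
$$(n_1-n_2)^2=-2\,n_1\cdot n_2\leq0.$$
Hence $|n_1^+-n_2^+|\leq|n_1^--n_2^-|$. This gives both uniqueness and the Lipschitz property.

\section{Laminarity}

It remains to prove the third item of Theorem 1. The next statement is an almost-complex version, for null classes, of the criterion of Dujardin \cite{Du} and de Th\'elin \cite{dT}.

\begin{prop}
Let $C_j$ be cycles with $\gamma(C_j)$ bounded, whose classes converge to $n$, where $n^2=0$. Then every weak limit $T$ of the $C_j$ is laminar.
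\end{prop}

By Lemma 1 we may assume that the components are immersed. All areas and integrals over $C_j$ are taken with the weights. The mean curvature of a $J$-curve is bounded in terms of $\nabla J$. So the Gauss equation and the Gauss--Bonnet formula bound the second fundamental form $\rm II$ by
$$\int_{C_j}|{\rm II}|^2\leq C\big(\gamma(C_j)+\omega\cdot C_j\big)\leq C'.$$

There is an $\epsilon_0>0$ such that, for small $r$, the following holds. If the integral of $|{\rm II}|^2$ over the intrinsic $4r$-ball about a point is at most $\epsilon_0$, then $|{\rm II}|\leq1/(10r)$ on the $2r$-ball. This is the usual rescaling argument, as in \cite{CS}: a sequence of counterexamples would converge to a holomorphic curve in ${\bf C}^2$ with zero total curvature and $|{\rm II}|\neq0$ at some point. Call a point {\it good} if it satisfies the hypothesis, and {\it bad} otherwise.

We claim that the bad points have area $O(r^2)$, uniformly in $j$. On each component take a maximal $8r$-separated set of bad points. Their weighted number is at most $C'/\epsilon_0$. The bad set is covered by their Voronoi cells, truncated at radius $8r$, and each cell is star-shaped about its centre. Let $G^-$ be the negative part of the Gauss curvature. In geodesic polar coordinates the area element $a(t,\theta)\,dt\,d\theta$ satisfies
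$$\partial_ta\leq1+\int_0^tG^-a.$$
So a cell has area at most $Cr^2(1+\int_{\rm cell}G^-)$. Summing over the cells proves the claim.

Choose finitely many disjoint balls $B_i\subset X$, of radii much smaller than $r$, which carry all but $r^2$ of the mass of $T$ and whose boundaries carry none. A sheet of $C_j$ in $B_i$ which contains a good point is a properly embedded disc. It is part of a graph of radius $r$ with uniform bounds, and these graphs form a compact family. Weight each sheet by the weight of its component. After passing to a subsequence, the resulting measures on the space of discs converge to a measure $\mu_i$. (Their total masses are bounded, by the area bound applied to the graphs in a slightly larger ball.) The currents
$$T_i=\int[\Delta]\,d\mu_i(\Delta)$$
satisfy $T_i\leq T$, and together they carry all but $O(r^2)$ of its mass.

Suppose that two distinct discs in the support of $\mu_i$ meet in $B_i$. Their intersections are isolated and positive, so they persist under small perturbations. There are then disjoint open sets of discs, each of positive measure, such that every disc in one meets every disc in the other. The weighted number of crossings of $C_j$ is therefore bounded below by a positive constant. But for any cycle $C=\sum w_aC_a$, Lemma 1 gives
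$$C^2\geq2\sum_aw_a^2\,\delta(C_a)+2\sum_{a<b}w_aw_b\,C_a\cdot C_b,$$
and $C_j^2\to n^2=0$. So the discs are pairwise disjoint. This proves Proposition 3, and with it Theorem 1.

\section{Discussion}

\subsection{Examples}

The model for Theorem 1 is a flat complex $2$-torus, although its complex structure is not generic. The null classes are those of the linear foliations by complex lines, and their rays form a $2$-sphere.

For a generic compatible structure on a K3 surface we obtain an $18$-sphere of rays. Most of the corresponding currents are not made of closed curves. For if a current in a null class is an integral of closed curves, then the classes which occur with positive measure are null and mutually orthogonal. The class of the current then lies in a rational isotropic subspace. There are countably many of these, each of dimension at most $3$. The same conclusion holds whenever $b^->b^+$.

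\subsection{The conformal type of the leaves}

Kamenova, Lu and Verbitsky \cite{KLV} showed that no complex K3 surface is Kobayashi hyperbolic. The analogous question for tamed almost-complex structures is open; see \cite[Remark 5]{NNP}. Our curves satisfy $\gamma\leq(K+D)\cdot A$, and the term involving $D$ stops us from concluding that the leaves are parabolic when $K=0$. A rigid closed curve, on the other hand, has $g-1=K\cdot C$.

\begin{question}
Can the cycles in Theorem 1 be replaced by cycles $C_j$, holomorphic for structures $J_j$ converging uniformly to $J$, with $[C_j]\to n$ and $\limsup\gamma(C_j)\leq K\cdot n$?
\end{question}

Hyperbolicity is an open condition, and it bounds the area of a curve by a multiple of $g-1$. So a positive answer would produce an entire curve for every compatible almost-complex structure on a K3 surface.

\end{document}
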